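\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\M}{\mathfrak{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Periodic Orbits in Analytic Mechanical Systems on Closed Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
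\maketitle

\begin{abstract}
A mechanical system on a closed surface has infinitely many periodic orbits at each energy above the maximum of the potential, by the theorem of Bangert and Franks. Below the maximum, a smooth system can have only two periodic orbits on each level of a whole interval of energies. We prove that this never happens for a real-analytic system: the energies at which a regular component has finitely many periodic orbits can accumulate only at the finitely many critical values. Near a nondegenerate minimum every level has infinitely many periodic orbits, with no twist or non-resonance assumption. For the double pendulum, with arbitrary masses and lengths, the same holds on all but finitely many levels. An example shows that isolated exceptions do occur in general. The proof continues the volume formula of \cite{CHHL23} analytically in the energy, up to a critical level where the volume is too singular to satisfy it.
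\end{abstract}

\bigskip
\noindent{\bf AMS Subject Classification:} 37J46, 70H12, 53D10, 70E17

\bigskip
\noindent{\bf Key Words:} mechanical system, periodic orbit, brake orbit, contact volume, rotation number

\tableofcontents

\section{Introduction and main results}

A mechanical system with two degrees of freedom is given by a connected surface $\Sigma$, a Riemannian metric $g$ and a potential $V:\Sigma\to\R$. Its Hamiltonian is
\begin{equation}\label{eq:H}
H(q,p)=\tfrac12|p|_g^2+V(q),\qquad (q,p)\in T^*\Sigma .
\end{equation}
Two classical examples with $\Sigma$ closed are the double pendulum, where $\Sigma$ is a torus, and the heavy rigid body with zero area constant, where $\Sigma$ is a sphere; see \cite{Koz85}. For $E>\max V$, the trajectories of energy $E$ are the geodesics of the Jacobi metric $(E-V)g$. Infinitely many of them are closed, the hard case of the sphere being due to Bangert \cite{Ban93} and Franks \cite{Fra92}. The subject of this paper is the corresponding question for $E<\max V$.

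Seifert \cite{Sei48} found a periodic orbit when the region $\{V\le E\}$ is a disk. Bolotin \cite{Bol78} and Gluck and Ziller \cite{GZ83} removed the topological restriction, and Giamb\`o, Giannoni and Piccione \cite{GGP15} found a second orbit in a disk. Near a nondegenerate minimum there are two orbits on each level by Weinstein \cite{Wei73}. The classical way to get infinitely many goes back to Birkhoff and Lewis \cite{BL34}, and needs non-resonance and twist conditions. Infinitely many orbits also exist for generic contact forms \cite{Iri15}, and slightly above a saddle-center under a convexity assumption \cite{dPS19}.

The strongest general result is due to Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CHHL23,CHHL2}, and extends a theorem of Hofer, Wysocki and Zehnder \cite{HWZ98}. It implies that a compact regular component of $H^{-1}(E)$ has either two or infinitely many periodic orbits. In the first case, the action $A$ and the Seifert rotation number $\rho$ of either orbit are tied to the contact volume by
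\begin{equation}\label{eq:key}
\rho=A^2/\vol .
\end{equation}
Hu, Ou and Qiao \cite{HOQ26} ruled out this case in the spatial anisotropic Kepler problem with $\beta\in(-1,0]$, by estimating $\rho$ on an explicit orbit and testing \eqref{eq:key}. The same test is applied to other symmetric problems of celestial mechanics in \cite{HQY25,HLOQS26,HOQY26}, and we take our strategy from these papers.

A general system has no explicit orbit, and \eqref{eq:key} may well hold at a given energy. We therefore compare the two sides as functions of $E$. Call a component of $H^{-1}(E)$ \emph{regular} if it contains no equilibrium, and put
\[
\cE=\{E:\ \text{some regular component of }H^{-1}(E)\text{ has only finitely many periodic orbits}\}.
\]
Periodic orbits are always counted geometrically.

\begin{thm}\label{thm:main}
Let $\Sigma$ be closed, and let $g$ and $V$ be real-analytic.
\begin{enumerate}
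\item[(i)] Every accumulation point of $\cE$ is one of the finitely many critical values of $V$.
\item[(ii)] If $q_*$ is a nondegenerate local minimum of $V$, then for all $E>V(q_*)$ close to $V(q_*)$, the component of $H^{-1}(E)$ near $(q_*,0)$ has infinitely many periodic orbits.
\item[(iii)] If $V$ is a Morse function, then $\cE$ can accumulate only at the values of local maxima. If moreover $V$ has only one local maximum and $\Sigma$ is not a sphere, then $\cE$ is finite.
\end{enumerate}
\end{thm}

The potential of the double pendulum is $-c_1\cos\theta_1-c_2\cos\theta_2$ with $c_1,c_2>0$. The potential of the heavy rigid body is a nonzero linear function on the unit sphere. Both are Morse functions with one local maximum, so we obtain

\begin{cor}
For all masses and lengths, the double pendulum has infinitely many periodic orbits on all but finitely many nonempty energy levels. For every heavy rigid body and every $\delta>0$, the Euler--Poisson equations with zero area constant have infinitely many periodic orbits at all but finitely many energies in $(\min V,\max V-\delta)$.
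\end{cor}

Theorem \ref{thm:main} comes from a statement about a single potential well, for which $\Sigma$ need not be compact. A \emph{well} is an increasing family $(D_E)_{a<E<b}$ of closed disks such that $D_E$ is a component of $\{V\le E\}$ containing no critical point of value $E$. Let $\M_E$ be the component of $H^{-1}(E)$ over $D_E$, and let $\Omega=\bigcup_E D_E$. The well \emph{has a rim} if $\overline\Omega$ is compact and $\partial\Omega$ contains a critical point of $V$. An energy $E\in(a,b)$ is \emph{periodic} if all orbits on $\M_E$ are periodic. It is \emph{exceptional} if it is periodic or if $\M_E$ has only finitely many periodic orbits.

\begin{thm}\label{thm:well}
Let $g$ and $V$ be real-analytic, and let $(D_E)_{a<E<b}$ be a well with a rim.
\begin{enumerate}
\item[(i)] The exceptional energies have no accumulation point in $(a,b)$.
\item[(ii)] If $D_E$ shrinks to a nondegenerate minimum as $E\downarrow a$, they do not accumulate at $a$.
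\item[(iii)] If all critical points on $\partial\Omega$ are nondegenerate saddles, then $\M_E$ has infinitely many periodic orbits for all $E<b$ close to $b$.
\end{enumerate}
\end{thm}

\begin{rem}
A harmonic oscillator with irrational frequency ratio has two periodic orbits on every level. So the rim is needed. Gluing the oscillator smoothly into a closed surface shows that analyticity is needed too. In Appendix \ref{app:example} we give an analytic Morse system on the torus with $\cE\neq\varnothing$, so the exceptions cannot be removed altogether. We do not know whether $\cE$ is always finite.
\end{rem}

\begin{rem}
The components in Theorem \ref{thm:main}(ii) are strictly convex in a cotangent chart. By Frauenfelder and Kang \cite{FK16}, such a component has two or infinitely many brake orbits, and infinitely many if it has a periodic orbit that is not a brake orbit. Hence each of them has infinitely many brake orbits.
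\end{rem}

Section \ref{sec:surfaces} describes the contact form, the volume and the brake orbits of a well. In Section \ref{sec:proof} we show that an accumulation of exceptional energies would carry \eqref{eq:key} all the way to the rim. The second derivative of the volume would then stay bounded, whereas in fact it blows up. Appendix \ref{app:normal} contains two lemmas on normal forms, and Appendix \ref{app:example} contains the example.

\section{Analysis of Energy Surfaces}\label{sec:surfaces}

From now on $g$ and $V$ are analytic, which always means real-analytic.

\subsection{The contact form and the volume}

We work over a compact part of $\Sigma$, namely $\Sigma$ itself or a neighborhood of $\overline\Omega$. Choose $\kappa>0$ with $\kappa|\Hess V|\le\frac12$ there, and put
\[
\lambda=p\,dq-\kappa\,d\big(p(\nabla V)\big).
\]
Then
\[
\lambda(X_H)=|p|^2-\kappa\Hess V(\dot q,\dot q)+\kappa|\nabla V|^2\ \ge\ \tfrac12|p|^2+\kappa|\nabla V|^2 .
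\]
So this one analytic form restricts to a contact form on every level, away from the equilibria. Let $\varphi^s$ be the flow of the analytic vector field $X_H/\lambda(X_H)$, which is the Reeb flow on each level. The involution $\iota(q,p)=(q,-p)$ satisfies $\iota^*\lambda=-\lambda$ and $\iota\varphi^s\iota=\varphi^{-s}$.

The Reeb period of a periodic orbit is its \emph{action} $A=\oint p\,dq$. We write $T$ for its period under $X_H$. Along a smooth family of periodic orbits parametrized by the energy, we have the classical relation
\begin{equation}\label{eq:dA}
A'(E)=T(E)>0 .
\end{equation}
On a compact set without equilibria, the actions of periodic orbits have a positive lower bound.

In a well, normalized gradient flows identify the circles $\partial D_E$ with each other analytically, and likewise the three-spheres $\M_E$. In particular $\Omega$ is open, $\Omega\cap\{V=E\}=\partial D_E$ for $a<E<b$, and $V=b$ on $\partial\Omega$.

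\begin{prop}\label{prop:vol}
In a well, the contact volume $\vol(E)=\int_{\M_E}\lambda\wedge d\lambda$ is analytic on $(a,b)$, and
\begin{equation}\label{eq:vol}
\vol(E)=4\pi\int_{D_E}(E-V),\qquad \vol'(E)=4\pi\Area(D_E),\qquad \vol''(E)=4\pi\oint_{\partial D_E}\frac{ds}{|\nabla V|}.
\end{equation}
If $\Sigma$ is closed, every well extends upward to a well with a rim.
\end{prop}

\begin{proof}
The volume is the integral of an analytic form over an analytic family of spheres, so it is analytic. By Stokes' theorem it is twice the Liouville volume of $\{q\in D_E,\ H\le E\}$. The fibers of this set are disks of area $2\pi(E-V)$. This gives the first formula, and the coarea formula gives the others.

Let $\Sigma$ be closed, and extend the well upward as far as possible. Then $b\le\max V$. As $V$ does not attain its supremum $b$ on $\Omega$, the set $\partial\Omega$ is not empty. If it contained no critical point, $\overline\Omega$ would be a component of $\{V\le b\}$ with regular boundary, and the gradient flow would extend the well beyond $b$.
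\end{proof}

Until Section \ref{sec:final} we fix a well with a rim. Note that $\vol$ and $\vol'$ are bounded on $(a,b)$.

\subsection{The brake orbits}

A \emph{brake point} is a point $y=(q,0)$ with $dV(q)\ne0$. A \emph{brake orbit} is a pair $(y,A)$, where $y$ is a brake point, $A>0$ and $\varphi^A(y)=y$. It is \emph{simple} if $A$ is the minimal period. By reversibility, $\varphi^A(y)=y$ holds exactly when $\varphi^{A/2}(y)$ is a brake point. In particular, a simple brake orbit contains exactly two brake points. The \emph{multipliers} are the eigenvalues of $d\varphi^A$ on the contact plane, and the orbit is \emph{nondegenerate} if they differ from $1$.

Fix a brake orbit $(y_0,A_0)$ of energy $E_0$. Use analytic coordinates $(x,E)$, with $E=V$, for the brake points near $y_0$. At a brake point, the derivative of $p(\nabla V)$ along $X_H$ is $-|\nabla V|^2\ne0$. Hence there is a unique analytic function $\sigma(x,E)$ close to $A_0/2$ such that
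\[
(Q,P):=\varphi^{\sigma(x,E)}(x,E)\qquad\text{satisfies}\qquad P(\nabla V)=0 .
\]
Write $P=F(x,E)\,\nu(Q)$, where $\nu$ is an analytic unit covector field annihilating $\nabla V$. The brake orbits near $(y_0,A_0)$ are then given by
\begin{equation}\label{eq:F}
F(x,E)=0,\qquad A=2\sigma(x,E).
\end{equation}

\begin{lem}\label{lem:brake}
\begin{enumerate}
\item[(i)] We have $\sigma_x=F\,\nu(Q_x)$.
\item[(ii)] At a nondegenerate brake orbit $F_x\ne0$. So the orbit has a locally unique continuation, analytic in $E$.
\item[(iii)] Suppose that nondegenerate brake orbits with energies $E_n\ne E_0$ converge to $(y_0,A_0)$. Then there is an injective analytic arc
\[
t\mapsto\big(x(t),\,E_0\pm t^k\big),\qquad |t|<t_0,
\]
of solutions of \eqref{eq:F} which passes through a subsequence of them at parameters $t_n\downarrow0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix $E$ and pull $\lambda$ back by $x\mapsto(Q,P)$. The form $\lambda$ vanishes on the zero section, and its restriction to the level is preserved by the Reeb flow. So the result is $\sigma_x\,dx$. Since $P(\nabla V)\equiv0$, it is also $P(Q_x)\,dx$.

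(ii) If $F=F_x=0$, then $\sigma_x=0$ and $d\varphi^{A/2}(\partial_x)$ is tangent to the zero section. By reversibility $d\varphi^A(\partial_x)=\partial_x$, so $1$ is a multiplier.

(iii) By (ii), $F\not\equiv0$. By the theorems of Weierstrass and Puiseux, the zero set of $F$ near $y_0$ is a finite union of such arcs, possibly together with the line $E=E_0$.
\end{proof}

The next lemma contains the singularity of the volume on which the proof rests.

\begin{lem}\label{lem:rim}
Let $E_n\uparrow b$, and let $(y_n,A_n)$ be brake orbits on $\M_{E_n}$ with bounded periods $T_n$ and with $\inf A_n>0$. Then a subsequence converges to a brake orbit $(y_*,A_*)$ of energy $b$, and the brake points near $y_*$ of energy $E<b$ belong to $\M_E$. Moreover, $\vol''$ is unbounded near $b$.
\end{lem}

\begin{proof}
Since $\overline\Omega$ is compact, a subsequence converges to a closed trajectory of $X_H$ through a point $y_*=(q_1,0)$. Its action is positive, so it is not constant, and $dV(q_1)\ne0$. Take a small box $U$ around $q_1$ in which $V$ is a coordinate. For $E$ close to $b$, the set $U\cap\{V\le E\}$ is connected and meets $D_E$, so it lies in $D_E$. This proves the claims about $y_*$. It also shows that $\dist(q_1,\partial D_E)\to0$ as $E\uparrow b$.

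Let $q_0\in\partial\Omega$ be a critical point, and let $r=\dist(q_0,q_1)>0$. There are $E_j'\uparrow b$ with $r_j=\dist(q_0,\partial D_{E_j'})\to0$. On $\overline\Omega$ we have $|\nabla V|\le C\dist(\cdot,q_0)$. As $\partial D_{E_j'}$ is connected, \eqref{eq:vol} gives
\[
\vol''(E_j')\ge\frac{4\pi}{C}\log\frac{r}{2r_j}\longrightarrow\infty .\qedhere
\]
\end{proof}

\subsection{The exceptional energies}

We shall use the following three results.

\begin{thm}[\cite{CHHL2,CHHL23}]\label{thm:CHHL}
Let $Y$ be a closed connected three-manifold, with a contact form whose contact structure has torsion first Chern class. If there are finitely many simple Reeb orbits, then there are exactly two, and $Y$ is a sphere or a lens space. If $Y=S^3$, both orbits have self-linking number $-1$, and their actions and Seifert rotation numbers satisfy
\[
\vol=A_1A_2,\qquad \rho_i=A_i^2/\vol\notin\mathbb Q .
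\]
In particular, their multipliers are $e^{\pm2\pi i\rho_i}$.
\end{thm}

\begin{thm}[\cite{CGM20,MR23}]\label{thm:Besse}
If all Reeb orbits of a contact form on $S^3$ are periodic, then a diffeomorphism carries it to the standard contact form on an ellipsoid
$\{\pi|z_1|^2/\alpha+\pi|z_2|^2/\beta=1\}\subset\C^2$ with $\alpha/\beta\in\mathbb Q$.
\end{thm}

\begin{thm}[Birkhoff, see {\cite[\S24]{SM71}}]\label{thm:Birkhoff}
Consider a fixed point of an analytic area-preserving map of the plane, with multipliers $e^{\pm2\pi i\rho}$ and $\rho\notin\mathbb Q$. If the map is not formally linearizable there, then it has infinitely many periodic orbits in every neighborhood of the point.
\end{thm}

Thus an exceptional energy $E$ determines two numbers $\alpha\le\beta$ with $\alpha\beta=\vol(E)$. They are the actions of the two orbits, or the parameters of the ellipsoid. The \emph{order} of $E$ is the denominator of $\alpha/\beta$ if $E$ is periodic, and $\infty$ otherwise.

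\begin{cor}\label{cor:axes}
Let $E$ be exceptional of order $N$, with $\beta/\alpha\notin\Z$. Then $\M_E$ contains two simple nondegenerate brake orbits, the \emph{short} and the \emph{long axis}, with actions $\alpha$, $\beta$ and multipliers $e^{\pm2\pi i\alpha/\beta}$, $e^{\pm2\pi i\beta/\alpha}$. Their return maps are formally linearizable. Any other simple periodic orbit has action $N\alpha$.
\end{cor}

\begin{proof}
Apart from the brake property, this follows from Theorems \ref{thm:CHHL} and \ref{thm:Birkhoff} if $N=\infty$, and from Theorem \ref{thm:Besse} if $N<\infty$. Each axis is the only simple orbit with its action, so it is invariant under $\iota$. Since $\iota$ reverses its orientation, it contains a fixed point of $\iota$.
\end{proof}

\begin{defi}
An energy as in Corollary \ref{cor:axes} is \emph{balanced} if the actions $A_1,A_2$ of the continuations of its two axes satisfy $A_1A_2=\vol$ at all nearby energies.
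\end{defi}

At a balanced energy, \eqref{eq:dA} and \eqref{eq:vol} give a bound for the periods of the axes:
\begin{equation}\label{eq:periods}
T_1\beta+T_2\alpha=\vol'(E)\le4\pi\Area(\Omega).
\end{equation}

\section{Proof of the Main Theorems}\label{sec:proof}

\subsection{The rotation number of the short axis}

We first turn a sequence of exceptional energies into a family of orbits along which the multipliers obey \eqref{eq:key}.

\begin{prop}\label{prop:arc}
Let $E_n\to E_*\in(a,b)$ be a strictly monotone sequence of exceptional energies whose orders are infinite or tend to infinity. After passing to a subsequence, the following hold.
\begin{enumerate}
\item[(i)] Every $E_n$ is balanced.
\item[(ii)] The short axes lie on an arc $(y(t),A(t))$ as in Lemma \ref{lem:brake}(iii), of energy $E(t)=E_*\pm t^k$. Its orbits are simple for $t\ne0$, and their multipliers are $e^{\pm2\pi i\rho(t)}$, where
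\[
\rho(t):=A(t)^2/\vol(E(t)).
\]
\item[(iii)] Either $\rho$ is an irrational constant, or $\rho'(t)\ne0$ for $t\ne0$. In the second case, $E(t)$ is periodic whenever $t\ne0$ and $\rho(t)\in\mathbb Q$. The orbit $(y(t),A(t))$ is then an axis, and $\{\alpha,\beta\}=\{A,\vol/A\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Actions have a lower bound $c>0$ at energies near $E_*$, so $c\le\alpha_n\le\beta_n\le\vol(E_n)/c$. If $\beta_n/\alpha_n$ is an integer, it equals the order. Hence it is not an integer for large $n$, and Corollary \ref{cor:axes} applies. Along a subsequence, both axes converge and lie on arcs as in Lemma \ref{lem:brake}(iii). On the side of $E_*$ that contains the $E_n$, the function $A_1A_2-\vol$ is a convergent power series in a root of $|E-E_*|$. It vanishes at every $E_n$, hence identically. This proves (i).

Along the short arc, the sum of the multipliers and $2\cos2\pi\rho(t)$ are analytic and agree at every $t_n$. So they agree everywhere. The covering multiplicity of $(y(t),A(t))$ is at most $A(t)/c$. For each $m\ge2$, the analytic condition $\varphi^{A(t)/m}(y(t))=y(t)$ fails at $t_n$, so it holds only at isolated values of $t$. Decreasing $t_0$ gives (ii).

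If $\rho$ is constant, it equals $\alpha_n/\beta_n$ for all $n$, and so it is irrational. Otherwise, decrease $t_0$ so that $\rho'\ne0$, $2\rho\notin\Z$ and $1/\rho\notin\Z$ for $t\neq0$. Let $f_t$ be the return map at $y(t)$ to the section $\{p(\nabla V)=0\}\cap\M_{E(t)}$, with return time near $A(t)$. It is analytic in all variables, and formally linearizable for $t=t_n$. Let $t\ne0$ be such that $\rho(t)$ is rational, with denominator $d$. Then $d\ge3$, and Lemmas \ref{lem:A1} and \ref{lem:A2} give $f_t^d=\mathrm{id}$ near the fixed point.

The return time $\tau$ of $f_t^d$ has differential $(f_t^d)^*\lambda-\lambda=0$, so it is constant. Thus $\varphi^\tau$ is the identity on an open subset of $\M_{E(t)}$, and by analyticity on all of it. Hence $E(t)$ is periodic. A simple nondegenerate orbit of an ellipsoid is one of the two coordinate circles, which gives the last claim.
\end{proof}

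\subsection{Continuation of the periodic levels}

The arc in Proposition \ref{prop:arc} could turn back at $E_*$. To exclude this we need to control limits of periodic levels, although we have no bounds on the diffeomorphisms in Theorem \ref{thm:Besse}. The following lemma is close in spirit to the spectral characterization of periodic Reeb flows in \cite{CGM20}. It also applies on the singular level $E=b$.

\begin{lem}\label{lem:Hofer}
Let $E_n\to E_*\in(a,b]$ be periodic energies with $\beta_n$ bounded. Let $\tau_n\to\tau>0$ be such that the distances of $\tau_n/\alpha_n$ and $\tau_n/\beta_n$ to $\Z$ tend to $0$. Suppose that $y$ is a limit of points of $\M_{E_n}$, is not an equilibrium, and has its Reeb trajectory defined on $[0,\tau]$. Then $\varphi^\tau(y)=y$.
\end{lem}

\begin{proof}
Suppose not. Then there is a small box $O$ around $y$, in which $H$ is a coordinate, such that $\varphi^{\tau_n}(O)\cap O=\varnothing$ for large $n$. The slices $O_n=O\cap H^{-1}(E_n)$ lie in $\M_{E_n}$, and the contact forms on them converge smoothly. By Darboux's theorem with parameters, the manifolds $\big(O_n\times(\frac12,1),d(r\lambda)\big)$ contain symplectic balls of one fixed radius $r_0$.

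By Theorem \ref{thm:Besse}, the symplectization of $\M_{E_n}$ is $\C^2\setminus\{0\}$, with $r=\pi|z_1|^2/\alpha_n+\pi|z_2|^2/\beta_n$. In this model $\varphi^{\tau_n}\times\mathrm{id}$ is the linear map $\mathrm{diag}(e^{2\pi i\epsilon_n},e^{2\pi i\epsilon_n'})$ with $\epsilon_n,\epsilon_n'\to0$. It is generated by $\pi(\epsilon_n|z_1|^2+\epsilon_n'|z_2|^2)$. Cut this function off between $r=1$ and $r=2$. We get compactly supported Hamiltonians whose oscillation tends to $0$ and whose time-one maps displace a symplectic ball of radius $r_0$. This contradicts Hofer's energy-capacity inequality \cite[Chapter 5]{HZ94}, by which the oscillation must be at least $\pi r_0^2$.
\end{proof}

\begin{prop}\label{prop:cross}
In Proposition \ref{prop:arc}, assume that the $E_n$ are periodic. Then $k$ is odd, so the arc covers energies on both sides of $E_*$.
\end{prop}

\begin{proof}
We have $\rho(0)=\lim\alpha_n/\beta_n\in(0,1]$. If $\rho(0)<1$, the limit orbit is nondegenerate. The zero set of $F$ is then a graph over $E$, and $k$ is odd because the arc is injective.

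Let $\rho(0)=1$, and put $A_*=\lim\alpha_n=\lim\beta_n$. By Lemma \ref{lem:Hofer}, $\varphi^{A_*}$ is the identity on $\M_{E_*}$. So this level is an ellipsoid with $\alpha,\beta\le A_*$ and $\alpha\beta=A_*^2$. Hence all its orbits have minimal period $A_*$.

We now reduce to a function on a circle, in the manner of Weinstein \cite{Wei78}. The functions $\sigma$ and $F$ are defined for all $x$ in the circle $\partial D_{E_*}$ and all $E$ near $E_*$. The map $Q(\cdot,E_*)$ is a diffeomorphism of this circle, so $\nu(Q_x)\ne0$ for $E$ near $E_*$. By Lemma \ref{lem:brake}(i), the critical points of $\sigma(\cdot,E)$ are exactly the brake orbits with action near $A_*$. For $E=E_n$ and large $n$, these lie on the two axes, by Corollary \ref{cor:axes}. In particular $\sigma(\cdot,E_n)$ is not constant. Its minimum $\alpha_n/2$ is attained on the short axis, and its maximum $\beta_n/2$ on the long axis.

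Suppose that $k$ is even. Then $x(t_n)$ and $x(-t_n)$ are distinct critical points of $\sigma(\cdot,E_n)$, and both tend to $x(0)$. The first is a minimum point. If the second were the other brake point of the short axis, we would get $\varphi^{A_*/2}(y(0))=y(0)$ in the limit, which is false. So it is a maximum point. By analyticity we can write
\[
\sigma(x,E)-\sigma(x(0),E)=(E-E_*)^m\,h(x,E),\qquad h(\cdot,E_*)\not\equiv0 .
\]
The maximum of $|h(\cdot,E_n)|$ is attained at $x(t_n)$ or at $x(-t_n)$. It therefore tends to $|h(x(0),E_*)|=0$, a contradiction.
\end{proof}

Call an open interval $J\subset(a,b)$ \emph{resonant} if, for every $N$, the periodic energies of order greater than $N$ are dense in $J$. In the second case of Proposition \ref{prop:arc}(iii), each half of the arc covers a resonant interval.

\begin{prop}\label{prop:climb}
If there is a resonant interval, then there are $c>0$ and balanced periodic energies $E_n\uparrow b$ with $\alpha_n\ge c$.
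\end{prop}

\begin{proof}
Let $J$ be resonant with $\overline J\subset(a,b)$, and let $c>0$ be a lower bound for the actions at energies in $J$. Let $\cQ\subset(a,b)$ be the set of limits of strictly increasing sequences of periodic energies with $\alpha\ge c$ and with orders tending to infinity. Then $J\subset\cQ$. By Proposition \ref{prop:arc}(i), it is enough to prove that $e:=\sup\cQ$ equals $b$.

Suppose that $e<b$. A diagonal argument gives $e\in\cQ$. Apply Propositions \ref{prop:arc} and \ref{prop:cross} at $e$. The numbers $\rho(t_n)$ are rational, so $\rho$ is not an irrational constant. Hence the arc covers a resonant interval $J'=(e,e+\delta)$. Regard $A$ as a function of $E$. It is continuous on $[e,e+\delta)$ and analytic on $J'$, and
\[
A(e)=\lim\alpha_n\ge c,\qquad \vol(e)/A(e)=\lim\beta_n\ge c .
\]
By \eqref{eq:dA}, $A$ is increasing. By Proposition \ref{prop:arc}(i), the balanced energies at which $\rho$ is rational are dense in $J'$. Near such an energy, $\vol/A$ is the action of the continuation of the other axis, so it has positive derivative. Hence $\vol/A$ is non-decreasing on $J'$. It follows that $\alpha=\min\{A,\vol/A\}\ge c$ at all energies of $J'$ where $\rho$ is rational. So $J'\subset\cQ$, contrary to the definition of $e$.
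\end{proof}

\subsection{Comparison with the volume at the rim}

\begin{prop}\label{prop:three}
On no open interval $J\subset(a,b)$ does any of the following hold.
\begin{enumerate}
\item[(a)] There are an irrational constant $\rho$ and an analytic family of brake orbits on $\M_E$, $E\in J$, with $A^2=\rho\vol$ and multipliers $e^{\pm2\pi i\rho}$.
\item[(b)] There is a constant $m>0$ such that $\varphi^{\tau(E)}=\mathrm{id}$ on $\M_E$ for all $E\in J$, where $\tau=\sqrt{m\vol}$.
\item[(c)] $J$ is resonant.
\end{enumerate}
\end{prop}

\begin{proof}
In each case we find brake orbits as in Lemma \ref{lem:rim} and show that $\vol''$ is bounded near $b$. This contradicts that lemma.

(a) Continue the family analytically to higher energies as far as possible, say up to $e\le b$. The formulas for the action and the multipliers persist. If $e<b$, the orbits accumulate on a brake orbit of energy $e$ with the same multipliers. This orbit is nondegenerate, so the family continues beyond $e$ by Lemma \ref{lem:brake}(ii). Therefore $e=b$.

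The action is increasing, so the period $T=A'=\rho\vol'/(2A)$ is bounded near $b$. Lemma \ref{lem:rim} gives a limit orbit of energy $b$, which is again nondegenerate. So $A$ extends analytically across $b$, and hence so does $\vol=A^2/\rho$.

(b) By analyticity, $\varphi^{\tau(E)}=\mathrm{id}$ on $\M_E$ for all $E\in(a,b)$. Every brake point of $\M_E$ thus gives a brake orbit of action $\tau(E)$. Its period is $\tau'=m\vol'/(2\tau)$, which is bounded near $b$. Lemma \ref{lem:rim} gives a limit orbit, and near it $\tau(E)=2\sigma(x,E)$ for $E<b$. So $\tau$ and $\vol=\tau^2/m$ extend analytically across $b$.

(c) Take $E_n\uparrow b$ from Proposition \ref{prop:climb}. By \eqref{eq:periods}, the periods of both axes are bounded. By Lemma \ref{lem:rim}, we may assume that the axes converge to brake orbits $(y_1,A_1^*)$ and $(y_2,A_2^*)$ of energy $b$. By Lemma \ref{lem:brake}(iii), we may also assume that they lie on families $(x_j(E),A_j(E))$, $b-\delta<E<b$, which are convergent power series in a root $t=(b-E)^{1/k}$. Since $E_n$ is balanced, the identity
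\[
\vol=A_1A_2
\]
holds near $E_n$, and hence on all of $(b-\delta,b)$. It remains to bound $A_j'$ and $A_j''$ for $j=1,2$.

Let $l$ be the other index. The multipliers of $(y_j,A_j^*)$ are $e^{\pm2\pi iA_j^*/A_l^*}$. If $A_j^*/A_l^*\notin\Z$, this orbit is nondegenerate and $A_j$ is analytic at $b$.

If $A_j^*/A_l^*\in\Z$, apply Lemma \ref{lem:Hofer} with $\tau_n=A_j(E_n)$. It shows that $\varphi^{A_j^*}$ fixes all brake points of energy $b$ near $y_j$. Hence
\[
2\sigma(x,E)=A_j^*+(E-b)\,u(x,E)
\]
with $u$ analytic. By Lemma \ref{lem:brake}(i), $u_x=0$ along the family. So the derivative of $u(x_j(E),E)$ is $w(E):=u_E(x_j(E),E)$, and
\[
A_j'=u+(E-b)\,w,\qquad A_j''=2w+(E-b)\,w'=2w+\frac tk\,\frac{dw}{dt}.
\]
Both are bounded, because $w$ is analytic in $t$ at $t=0$.
\end{proof}

\subsection{The proof of the main theorems}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:well}]
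(i) Let $E_n\to E_*\in(a,b)$ be a strictly monotone sequence of exceptional energies. Suppose first that their orders are bounded. Along a subsequence, $\alpha_n/\beta_n$ is then a fixed reduced fraction $m_1/m_2$. The ellipsoid $\M_{E_n}$ has the common period $\tau(E_n)$, where $\tau=\sqrt{m_1m_2\vol}$. The condition $\varphi^{\tau(E)}|_{\M_E}=\mathrm{id}$ is analytic in $E$, so it holds near $E_*$. This is case (b) of Proposition \ref{prop:three}. If the orders are not bounded, Proposition \ref{prop:arc} leads to case (a) or case (c). All three cases are impossible.

\medskip
(ii) In an analytic chart centered at the minimum, put $E=a+s^2$ and
\[
H_s(q,p)=s^{-2}\big(H(sq,sp)-a\big).
\]
This family of mechanical Hamiltonians is analytic in $s$ across $s=0$, and $H_0$ is a positive definite quadratic form. The components of $H_s^{-1}(1)$ near $H_0^{-1}(1)$ form an analytic family of contact spheres. For $s>0$ they are copies of $\M_{a+s^2}$, with actions divided by $s^2$ and volume divided by $s^4$. So the multipliers and $A^2/\vol$ are unchanged.

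The proofs of Lemma \ref{lem:brake} and Proposition \ref{prop:arc}, and the argument for bounded orders above, use the energy only as an analytic parameter. They therefore apply to this family at $s=0$. If exceptional energies accumulated at $a$, then one of (a), (b), (c) would hold for the original system on an interval $(a,a+\delta)$. This is impossible.

\medskip
(iii) Suppose that $E_n\uparrow b$ and that each $\M_{E_n}$ has only two periodic orbits. We claim that periodic orbits on $\M_{E_n}$ with bounded action and bounded mean index have bounded period, and have action bounded away from zero.

Let $U'\Subset U$ be small neighborhoods of the equilibria over $\partial\Omega$. Near each saddle choose a unit vector field $Z$ with $\Hess V(Z,Z)\ge2\omega^2>0$. The velocity is small in $U$. So along an orbit segment in $U$, the second variation of the Lagrangian action in the direction $f(t)Z$ is at most $\int(\dot f^2-\omega^2f^2)\,dt$. A segment of duration $L$ thus has Dirichlet Morse index at least $\omega L/\pi-1$. The mean index is the growth rate of the Morse index under iteration \cite{Lon02}. It therefore bounds the duration of the segments in $U$.

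Outside $U'$, the function $\lambda(X_H)$ has a positive lower bound on the levels $\M_{E_n}$. Hence the action bounds both the time spent outside $U'$ and the number of passages from $U'$ to $\partial U$. So the period is bounded. An orbit contained in $U$ lies on a center manifold, where $H\ge b$ \cite{Mos58}. Our orbits therefore leave $U$, and their limits are not constant. This proves the claim.

An orbit with self-linking number $-1$ and Seifert rotation number $\rho$ has mean index $2+2\rho$; see \cite[\S5]{CHHL23}. The short axis has action at most $\sqrt{\vol}$ and mean index less than $4$, so the claim applies to it. Then $\beta_n$ and $\beta_n/\alpha_n$ are bounded, and the claim applies to the long axis too. By Lemmas \ref{lem:rim} and \ref{lem:brake}(iii), there are a root $t=(b-E)^{1/k}$ and a function $G(t)$, analytic at $0$, such that along a subsequence
\begin{equation}\label{eq:G}
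\vol(E_n)=\alpha_n\beta_n=G(t_n).
\end{equation}

Near a saddle take analytic coordinates with $V=b-x_1x_2$, and write the area form as $\sum m_{ij}x_1^ix_2^j\,dx_1dx_2$, where $m_{00}>0$. Put $\eta=b-E$. Each passage of $\partial D_E$ through a small coordinate square contributes
\[
-\log\eta\,\sum_i m_{ii}\eta^i+(\text{a function analytic in }\eta)
\]
to $\oint ds/|\nabla V|$. The rest of the curve contributes an analytic function. Integrating \eqref{eq:vol} twice, we get $\vol=G_1(t)+G_2(t)\log t$, with $G_1,G_2$ analytic at $0$ and $G_2\not\equiv0$. By \eqref{eq:G}, $\log t$ agrees with the meromorphic function $(G-G_1)/G_2$ along a sequence tending to $0$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y$ be a regular component of $H^{-1}(E)$, and let $D$ be its projection to $\Sigma$. If $D=\Sigma$, then $Y$ has infinitely many periodic orbits, because every closed Riemannian surface has infinitely many closed geodesics \cite{Ban93,Fra92}. Suppose that $D$ has boundary and is not a disk. A nowhere vanishing covector field on $D$ gives a continuous section of $Y\to D$, so $\pi_1(Y)$ is infinite. The contact structure $\xi$ satisfies $\xi\oplus\C\cong T\Sigma\otimes\C$, so $2c_1(\xi)=0$. By Theorem \ref{thm:CHHL}, there are again infinitely many periodic orbits. Thus only disks contribute to $\cE$.

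Between consecutive critical values, the disk components of $\{V\le E\}$ form finitely many wells. Each extends to a well with a rim, by Proposition \ref{prop:vol}. So (i) and (ii) follow from Theorem \ref{thm:well}(i) and (ii).

For (iii), let $e$ be a critical value that is not the value of a local maximum. Consider a well defined on one side of $e$. If it extends across $e$, Theorem \ref{thm:well}(i) applies. If it ends at $e$ from below, all critical points on $\partial\Omega$ are saddles, and Theorem \ref{thm:well}(iii) applies. If it begins at $e$, then $\bigcap_E D_E$ is a nondegenerate minimum or contains a saddle of value $e$. In the first case Theorem \ref{thm:well}(ii) applies. In the second case $\M_E$ contains a hyperbolic Lyapunov orbit for $E$ close to $e$ \cite{Mos58}, so it has infinitely many periodic orbits by Theorem \ref{thm:CHHL}. Hence $\cE$ does not accumulate at $e$.

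Finally, suppose that there is only one local maximum and that $\Sigma$ is not a sphere. For $E$ near $\max V$, the set $\{V\le E\}$ is $\Sigma$ or the complement of an open disk in $\Sigma$, and it is not a disk. So the bounded set $\cE$ has no accumulation point, and it is finite.
\end{proof}

\appendix

\section{Normal forms of area-preserving maps}\label{app:normal}

Let $f_t$, $|t|<t_0$, be an analytic family of germs of maps of $(\R^2,0)$. Assume that $f_t$ preserves an area form depending analytically on $t$, and has multipliers $e^{\pm2\pi i\rho(t)}$, with $\rho$ analytic and not constant.

We recall a standard observation. Suppose that a map has the form $L+f_d+\cdots$, where $L$ is diagonalizable and $f_d\ne0$ is homogeneous of degree $d\ge2$ and commutes with $L$. Then its $d$-jet is not linearizable. Indeed, a linearization tangent to the identity would give $f_d=L\circ\psi_d-\psi_d\circ L$, and the right side has no resonant monomials.

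\begin{lem}\label{lem:A1}
Suppose that $f_{t_n}$ is formally linearizable for a sequence $t_n\to0$ with $t_n\ne0$. Then for each $N$, the $N$-jet of $f_t$ is linearizable for all $t$ outside a set with no accumulation point in $(-t_0,t_0)$.
\end{lem}

\begin{proof}
Work over the field of complex-valued meromorphic functions on $(-t_0,t_0)$. The element $\Lambda=e^{2\pi i\rho}$ is not a root of unity. So the linear part can be diagonalized over this field, and the Poincar\'e--Dulac procedure brings the $N$-jet to the form
\[
(u,v)\mapsto\Big(\Lambda u+\sum_{j\ge1} a_j\,u(uv)^j,\ \ \Lambda^{-1}v+\sum_{j\ge1} b_j\,v(uv)^j\Big).
\]
Only finitely many meromorphic functions occur in the conjugacy and its inverse. It can therefore be evaluated outside a set with no accumulation point, in particular at $t_n$ for large $n$. By the observation above, $a_j(t_n)=b_j(t_n)=0$ for these $n$. Hence all $a_j$ and $b_j$ vanish identically.
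\end{proof}

The last step of the next proof is the known fact that a Hamiltonian center with a homogeneous nonlinearity is never isochronous \cite{CD97,GGMM97}.

\begin{lem}\label{lem:A2}
Assume the conclusion of Lemma \ref{lem:A1}. If $\rho(t_1)$ is rational with denominator $d\ge3$ and $\rho'(t_1)\ne0$, then $f_{t_1}^d=\mathrm{id}$.
\end{lem}

\begin{proof}
The multipliers at $t_1$ are not real. So near $t_1$ there are Darboux coordinates $z$, depending smoothly on $t$, in which $df_t(0)$ is a rotation. Suppose that $f_{t_1}^d\ne\mathrm{id}$. This map is analytic and tangent to the identity, so its Taylor series has a first nonlinear term, of degree $n-1\ge2$.

The $(2n-1)$-jets of area-preserving germs form a Lie group. Its Lie algebra consists of the polynomial Hamiltonians with terms of degrees $2,\dots,2n$. The jet of $f_{t_1}^d$ is the exponential of an element without quadratic part. The adjoint action of this element is nilpotent, so $\exp$ is a local diffeomorphism there. Hence, for $t$ near $t_1$, the jet of $f_t^d$ is that of the time-one map of a smooth family
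\[
h_t(z)=\tfrac12\delta(t)|z|^2+\sum_{j=3}^{2n}h_{j,t}(z),\qquad \delta(t)=\pm2\pi d\,\big(\rho(t)-\rho(t_1)\big),
\]
where $h_{j,t}$ is homogeneous of degree $j$. Here $h_{n,t_1}\ne0$, and $h_{j,t_1}=0$ for $j<n$. Since the zero of $\delta$ is simple, $h_{j,t}=O(\delta)$ for $j<n$.

For $t\ne t_1$ near $t_1$, the jet of $f_t^d$ is linearizable. So the Birkhoff normal form of $h_t$ has no terms of degrees $3,\dots,2n$. Let $t\to t_1$ on the side where $\delta>0$, and put $\epsilon=\delta^{1/(n-2)}$. Then
\[
\frac{h_t(\epsilon z)}{\delta\epsilon^2}\longrightarrow h_\infty(z):=\tfrac12|z|^2+h_{n,t_1}(z).
\]
For a fixed quadratic part, the Birkhoff coefficients depend continuously on the Hamiltonian. So they vanish up to degree $2n$ for $h_\infty$ as well. The small oval $\{h_\infty=e\}$ therefore encloses the area $2\pi e+O(e^n)$.

On the other hand, put $I=|z|^2/2$ and $m=n/2>1$, and write $h_\infty=I+I^m\chi(\theta)$. Solving $h_\infty=e$ for $I$, we find that the area is
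\[
\int_0^{2\pi}I\,d\theta=2\pi e-e^{m}\int_0^{2\pi}\chi\,d\theta+m\,e^{n-1}\int_0^{2\pi}\chi^2\,d\theta+o(e^{n-1}).
\]
Since $m<n-1$, both integrals vanish. Thus $\chi=0$, which contradicts $h_{n,t_1}\ne0$.
\end{proof}

\section{An analytic system with an exceptional energy}\label{app:example}

The metric $ds^2/(1+s^4)$ and the Morse function
\[
u(s)=\frac{s^2+s^4}{1+s^4}
\]
are analytic on the circle $\R\cup\{\infty\}$. Moreover $u$ is even, $u(0)=0$, $u(1)=1$ and $u'>0$ on $(0,1]$. For an irrational $\omega>0$, consider on the torus the Hamiltonian
\[
H=\Big[\tfrac12(1+s_1^4)\,p_1^2+u(s_1)\Big]+\Big[\tfrac12\omega^2(1+s_2^4)\,p_2^2+u(s_2)\Big].
\]
The component of $H^{-1}(1)$ over the disk around $(0,0)$ is regular. On it, the two brackets are first integrals with values $e$ and $1-e$, where $0\le e\le1$. The first oscillator satisfies $\dot s_1^2=2\big(e-s_1^2-(1-e)s_1^4\big)$. With $s_1=\sqrt e\,w$ this becomes
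\[
\dot w^2=2\big(1-w^2-e(1-e)w^4\big).
\]
So its period satisfies $T(e)=T(1-e)$, and the second oscillator has period $T(1-e)/\omega=T(e)/\omega$. Hence none of the tori with $0<e<1$ contains a periodic orbit. The component has exactly two periodic orbits, given by $e=0$ and $e=1$, and so $1\in\cE$. The rest of this level consists of the two equilibria over $(0,\infty)$ and $(\infty,0)$.

\end{document}
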